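\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\FF{{\mathbb F}}
\def\Ad{{\mathbb A}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\gg{{\mathfrak g}}
\def\cc{{\mathfrak c}}
\def\dd{{\mathfrak d}}
\def\mm{{\mathbf m}}
\def\ad{{\mathrm{ad}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1.}\ }
\newenvironment{st}[1]{\hd{#1}\itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\hd{#1}}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf The thin part of a congruence lattice over any global function field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the quotients of a Bruhat--Tits building in positive
characteristic by congruence lattices converge to the building in the sense
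of Benjamini and Schramm, with a power saving. In a quotient of volume $V$,
the injectivity radius is at least a constant times $\log V$ outside a set
of volume $O(V^{1-\alpha})$. The bound is uniform in the global field, the
form of the group and the level, and holds in every rank and every positive
characteristic.

We also prove the function field case of the fixed point estimate of Finis
and Lapid for arbitrary congruence subgroups.
\end{abstract}

\subsection*{Introduction}

A congruence quotient of large volume is expected to look like its universal
cover around most of its points. This property, Benjamini--Schramm
convergence, underlies limit formulas for Betti numbers and for
multiplicities of automorphic forms.

For lattices in Lie groups much is known. Ab\'ert, Bergeron, Biringer,
Gelander, Nikolov, Raimbault and Samet [A+, Theorem 1.12] proved convergence,
with a power saving, for the congruence subgroups of a fixed cocompact
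arithmetic lattice. The group-theoretic estimate behind this was found
independently by Finis and Lapid [FL]. After work of Raimbault [Rai] and
Fr\c{a}czyk [Fr] in dimensions $2$ and $3$, Fr\c{a}czyk, Hurtado and Raimbault
[FHR] proved convergence for all sequences of congruence lattices. Their
proof gives no general rate. They conjecture that, in volume $V$, the
$(\beta\log V)$-thin part has volume at most $V^{1-\alpha}$
[FHR, Conjecture 1.1].

Finis and Lapid raise the case of function fields at the end of the
introduction to [FL]. Their method uses the correspondence between closed
subgroups and Lie algebras, which is not available there. For example,
$SL_2(\FF_p[[t^2]])$ is closed and Zariski dense in $SL_2(\FF_p[[t]])$ but is
not open. The best result in positive characteristic that we know of comes
from ergodic theory. Gelander and Levit [GeL, Theorem 1.1] proved that, in
simply connected groups of rank at least $2$ with property $(T)$, irreducible
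lattices of growing covolume accumulate only at central invariant random
subgroups. In good characteristic, the discreteness theorem of Gelander,
Levit and Margulis [GLM] turns this into Benjamini--Schramm convergence.
That approach needs no congruence hypothesis, but it gives no rate and does
not apply to groups with a factor of rank one.

Here we settle the problem for all congruence lattices in positive
characteristic, in the quantitative form that [FHR] conjecture for Lie groups.

Fix a prime $p$ and an irreducible reduced root system $\Phi$. For
$1\le i\le s$ let $k_i$ be a local field of characteristic $p$, and let
${\bf H}_i$ be an isotropic, simply connected $k_i$-group of absolute type
$\Phi$. Put $H=\prod{\bf H}_i(k_i)$ and $H^\ad=\prod{\bf H}_i^\ad(k_i)$.
Both groups act on the product $\mathcal B$ of the Bruhat--Tits buildings.

\hd{Definition} Let $K$ be a global function field, $S=\{v_1,\dots,v_s\}$ a
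set of places and $G$ a simply connected $K$-group of type $\Phi$, with
identifications $K_{v_i}=k_i$ and $G\otimes K_{v_i}={\bf H}_i$. Let $\Ad^S$
be the ring of adeles away from $S$. A subgroup $\Gamma$ of
$G^\ad(K)\subseteq H^\ad$ is a {\bf congruence lattice} if it contains, with
finite index, the image of $G(K)\cap U$ for some compact open subgroup $U$
of $G(\Ad^S)$.

\medskip
We put $\vol(\Gamma)=\sum_\cc|\Gamma_\cc|^{-1}$, where $\cc$ runs over the
chambers of $\mathcal B$ modulo $\Gamma$. A chamber $\cc$ is {\bf $r$-thin}
if some $\gamma\ne1$ in $\Gamma$ moves it by gallery distance at most $r$.
The same sum taken over the $r$-thin chambers is denoted by
$\vol_{\le r}(\Gamma)$.

\begin{st}{Theorem A}
There are constants $\alpha>0$ and $C$, depending only on the groups
${\bf H}_i$, such that
$$\vol_{\le r}(\Gamma)\le C^{r+1}\vol(\Gamma)^{1-\alpha}$$
for every congruence lattice $\Gamma$ in $H^\ad$ and every integer $r\ge0$.
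\end{st}

In particular there is $\beta>0$ such that
$\vol_{\le r}(\Gamma)\le C\vol(\Gamma)^{1-\alpha/2}$ whenever
$r\le\beta\log\vol(\Gamma)$. The field $K$ and the group $G$ may vary with
$\Gamma$. The lattice may have torsion and need not be cocompact, and the
primes $2$, $3$ and $5$ are not excluded.

The dependence on the level is controlled by our second result, the function
field case of the estimate in [FL] and [A+, \S5].

\begin{st}{Theorem B}
There is $\varepsilon>0$, depending only on $p$ and $\Phi$, with the
following property. Let $K,S,G,U$ be as in the definition, let
$\Delta_0=G(K)\cap U$, and let $\gamma\in\Delta_0$ be non-central. Then there
is a constant $C(\Delta_0,\gamma)$ such that, for every congruence subgroup
$\Delta$ of $\Delta_0$, the number of fixed points of $\gamma$ on
$\Delta_0/\Delta$ is at most
$$C(\Delta_0,\gamma)\,|\Delta_0:\Delta|^{1-\varepsilon}.$$
\end{st}

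Theorem 3.4 makes the dependence on $\gamma$, $K$ and $G$ explicit. We record
two consequences of the bound on the thin part. The first is a limit
multiplicity formula with an error term.

\begin{st}{Corollary C}
Fix a Haar measure on $H$ and a locally constant function $f$ on $H$ of
compact support. Let $\Delta=G(K)\cap U$, with $G$ anisotropic over $K$, and
let $V$ be the volume of $\Delta\backslash H$. Then
$$\frac1V\tr\big(f\,|\,L^2(\Delta\backslash H)\big)
=\sum_{z\in\Delta\cap Z(H)}f(z)+O(V^{-\alpha}),$$
where the implied constant does not depend on $K$, $G$ or $U$.
\end{st}

\begin{st}{Corollary D}
Let $k=\FF_{q_0}((t))$. For every congruence lattice $\Gamma$ in $PGL_2(k)$,
the first Betti number of the graph $\Gamma\backslash\mathcal B$ is at least
$$\frac{q_0-1}{q_0+1}\vol(\Gamma)-C\vol(\Gamma)^{1-\alpha}.$$
\end{st}

For a congruence subgroup of a Drinfeld modular group this Betti number is
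the genus of the Drinfeld modular curve [Ge].

The covolume of a congruence lattice has three sources: the genus of $K$, the
ramification of $G$, and the level. We show that each is small if a
proportion $\eta$ of the chambers is thin.

For the level, we show that a bounded product of commutators of random
conjugates of one element has bounded density on the adelic group. A subgroup
containing many of these conjugates therefore has small index. The passage
from an integrability estimate to bounded density by Young's inequality
follows Glazer, Hendel and Sodin [GHS]. Integrability over a fixed local field
of positive characteristic is proved by Glazer and Hendel in the appendix to
[AGKS]. We need, and prove, bounds that are uniform in the place. We also use
minimal degrees of representations in the manner of Sarnak--Xue [SX] and
Gowers [Go], and lifted commutators as in Pink [Pi].

For the genus and the ramification, we translate the thin part by a Hecke
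operator at an auxiliary place $w$. This produces many elements of
$G^\ad(K)$ with poles only at $S$ and $w$, and hence large Riemann--Roch
spaces. The averaging argument is modelled on those of Eskin--Margulis [EM]
and [GLM]. No spectral gap for automorphic forms is needed.

Section 1 sets up integral structures and measures, and Section 2 bounds
sublevel sets. Theorem B is proved in Section 3. Section 4 treats Hecke
translates, which are applied in Section 5 to the cusps, the genus and the
discriminant. Theorem A and its corollaries are proved in Section 6.

\subsection*{1. Frames and measures}

Throughout, $K$ has genus $g$, constant field $\FF_q$ and adele ring $\Ad$.
For a place $w$ we write $O_w$ for the ring of integers of $K_w$, $\pi_w$
for a uniformizer, $\FF_w$ for the residue field and $q_w$ for its order.
We normalize $|\pi_w|_w=q_w^{-1}$. The valuation ring of $\bar K_w$ is
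$\bar O_w$; it contains its residue field $\bar\FF_p$. In Sections 1--4 the
letter $C$ denotes a constant depending only on $p$ and $\Phi$, unless stated
otherwise. It may change from line to line.

Let $G_0$ be the split simply connected $\FF_p$-group of type $\Phi$, and let
$d$ be its dimension. Fix a split maximal torus and a Borel subgroup
$T_0\subseteq B_0$. Let $V_1,\dots,V_l$ be the simple modules whose highest
weights are the fundamental weights, and put
$$\cA_0=\prod_{i=1}^l\End(V_i),\qquad N=\dim\cA_0.$$
The map $G_0\to\prod SL(V_i)\subseteq\cA_0$ is a closed immersion. Indeed its
kernel meets $T_0$ trivially, and the Lie algebra of the kernel contains no
simple root vector, hence no root vector. We call the matrix entries the
{\it standard coordinates} on $\cA_0$. Let $\tr$ be the sum of the traces on
the $V_i$. The form $\tr(ab)$ has determinant $\pm1$ in the standard basis.

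The group ${\rm Aut}(G_0)$ acts on the algebra $\cA_0$, preserving $G_0$ and
$\tr$. By twisting, $G$ is embedded in a $K$-algebra $\cA$ with a trace
$\tr:\cA\to K$, and $G^\ad$ acts on $\cA$ by conjugation. The commutator
$[a,b]=aba^{-1}b^{-1}$ factors through a $K$-morphism
$G^\ad\times G^\ad\to G$. {\it Commutators of elements of $G^\ad$ are always
taken in $G$.} We write $c^x=x^{-1}cx$.

\hd{Definition} A {\bf frame} at $w$ is an isomorphism
$G\otimes\bar K_w\to G_0\otimes\bar K_w$. A {\bf system of frames} consists
of a frame at every place, almost all of them induced by a single isomorphism
over $\bar K$.

\medskip
A frame identifies $\cA\otimes\bar K_w$ with $\cA_0\otimes\bar K_w$. Let
$|b|_w$ be the largest absolute value of a standard coordinate of $b$, and
let $\|\cdot\|_w$ be the associated operator norm. Suppose that
$c\in G^\ad(\bar K_w)$ has the lift $\tilde c=(c_i)\in G_0(\bar K_w)$. Then
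$\|c\|_w=\max_i|c_i|_w|c_i^{-1}|_w$. Hence $\|c\|_w=\|c^{-1}\|_w\ge1$, with
equality to $1$ exactly when $\tilde c\in G_0(\bar O_w)$. Also
$|[c,c']|_w\le\|c\|_w\|c'\|_w$. We put
$$\delta_w(c)=\|c-1\|_w\le\|c\|_w.$$
For an adelic element $c$ we put $\delta(c)=\prod_w\delta_w(c_w)$ and
$\delta^S(c)=\prod_{w\notin S}\delta_w(c_w)$.

At the places in $S$ we use frames of the groups ${\bf H}_i$ chosen once and
for all. The other frames are chosen by the following known argument
(compare [La, Lemma 2.4]).

\begin{st}{Lemma 1.1}
For every compact subgroup $Q$ of $G^\ad(\Ad^S)$ there is a system of frames
such that $\|c\|_w=1$ for all $c\in Q$ and all $w\notin S$.
\end{st}

\begin{pf}
Any isomorphism over $\bar K$ works at almost all places. At a remaining
place, the projection of $Q$ is a compact subgroup of $G_0^\ad(L)$ for a
finite extension $L$ of $K_w$. It fixes the barycentre of a facet of the
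building, which we may conjugate into the apartment of $T_0$. This point has
rational coordinates. So over a further finite extension it is a
$T_0$-translate of the origin, whose stabilizer is the group of integral
points.
\end{pf}

Fix a system of frames. For $w\notin S$ let
$$\Lambda_w=\{b\in\cA\otimes K_w:|b|_w\le1\},\qquad P_w=G(K_w)\cap\Lambda_w.$$
Then $\Lambda_w$ is an $O_w$-order and $P_w$ is a compact open subgroup. Let
$\nu_w$ be the Haar probability measure of $P_w$, and put
$P=\prod_{w\notin S}P_w$ and $\nu=\prod\nu_w$. Let $e_1,\dots,e_N$ be an
$O_w$-basis of $\Lambda_w$, with dual basis $\ell_1,\dots,\ell_N$, and put
$$M_w=|\det(\tr(e_ie_j))|_w^{-1},\qquad M=\prod_{w\notin S}M_w.$$
Each $M_w$ is a non-negative integral power of $q_w$. The standard
coordinates are $\bar O_w$-linear combinations of the $\ell_j$. By Cramer's
rule the $\ell_j$ are combinations of the standard coordinates with
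coefficients of absolute value at most $M_w$.

We call $w$ {\bf good} if $w\notin S$ and $M_w=1$. Almost all places are
good. At a good place $\Lambda_w\otimes\bar O_w=\cA_0\otimes\bar O_w$. So the
norms of non-zero $K_w$-rational operators are integral powers of $q_w$.
Moreover the schematic closure $\cG_w$ of $G$ in $\Lambda_w$ becomes $G_0$
over $\bar O_w$. Thus $\cG_w$ is a semisimple group scheme and
$P_w=\cG_w(O_w)$.

Let $\omega_0$ be a non-zero invariant volume form on $G_0$ over $\FF_p$.
Automorphisms preserve it up to sign. So its pullback by any frame is
$\pm a\omega$, where $\omega$ is a fixed invariant form over $K$ and
$a^2\in K^*$ is fixed. We obtain Haar measures $\mu_w=|a|_w|\omega|_w$ on the
groups $G(K_w)$, and $\mu_w$ depends only on $G\otimes K_w$. At a good place,
the order formula for finite reductive groups gives
$\mu_w(P_w)=q_w^{-d}|\cG_w(\FF_w)|=\prod_{i=1}^l(1-\epsilon_iq_w^{-d_i})$,
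with $|\epsilon_i|=1$ and $d_i\ge2$. Hence
$$\mu_w(P_w)^{\pm1}\le1+Cq_w^{-2}.\eqno(1)$$
Put $\mu_S=\prod_{v\in S}\mu_v$ and $\mu^S=\prod_{w\notin S}\mu_w$. By the
product formula $q^{(1-g)d}\mu_S\mu^S$ is the Tamagawa measure.

We use two global theorems. Since $H$ is non-compact, $G(K)$ is dense in
$G(\Ad^S)$ (strong approximation [Pr]). The Tamagawa measure of
$G(K)\backslash G(\Ad)$ is $1$ (Gaitsgory--Lurie [GaL]). So for compact open
$U\le G(\Ad^S)$ and $\Delta=G(K)\cap U$ we have
$$G(K)\backslash G(\Ad)=\Delta\backslash(H\times U),\qquad
\mu_S(\Delta\backslash H)=q^{(g-1)d}/\mu^S(U).\eqno(2)$$

Let $\cF$ be a finite-dimensional $\FF_p$-space of regular functions on
$G_0^n$. For $F\in\cF\otimes\bar K_w$ let $\|F\|$ be the largest absolute
value of a coefficient of $F$ in an $\FF_p$-basis of $\cF$. If $\|F\|=1$,
the reduction of $F$ is a non-zero function on $G_0(\bar\FF_p)^n$. It follows
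that $\|F\|$ is always the maximum of $|F|_w$ on $G_0(\bar O_w)^n$.

\begin{st}{Lemma 1.2}
If $w$ is good and $F\in\cF\otimes\bar K_w$, then
$$\nu_w^n\{x:|F(x)|_w<\|F\|\}\le C/q_w,$$
where $C$ also depends on $n$ and $\cF$.
\end{st}

\begin{pf}
We may assume that $\|F\|=1$. The zeros of the reduction of $F$ form a
subvariety of $(\Lambda_w\otimes\bar\FF_p)^n$ of bounded degree and of
dimension less than $nd$. It contains at most $Cq_w^{nd-1}$ points of
$(\Lambda_w\otimes\FF_w)^n$. Now use (1) and the surjectivity of
$P_w\to\cG_w(\FF_w)$.
\end{pf}

\begin{st}{Lemma 1.3}
The Lie algebra $\gg$ of $G_0$ over $\bar\FF_p$ has no non-zero quotient
module on which $G_0$ acts trivially.
\end{st}

\begin{pf}
The kernel of such a quotient is an ideal containing all root spaces. So it
contains the differentials of the coroots. These span ${\rm Lie}\,T_0$
because $G_0$ is simply connected.
\end{pf}

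\subsection*{2. Sublevel sets}

The point of the next estimate is that its constants do not depend on the
place, however wildly $G$ is ramified there.

\begin{st}{Proposition 2.1}
Given $n$ and $\cF$, there are constants $C$ and $0<\theta\le1$ such that,
for all $w\notin S$, all non-zero $F\in\cF\otimes\bar K_w$ and all $\tau>0$,
$$\mu_w(P_w)\ge(2M_w)^{-C},\qquad
\nu_w^n\{x:|F(x)|_w\le\tau\|F\|\}\le(2M_w)^C\tau^\theta.$$
\end{st}

\begin{pf}
We may assume that $\tau<1$ and $\|F\|=1$, and that $\cF$ is stable under
left translations. It suffices to prove both bounds with $L=q_wM_w$ in place
of $2M_w$. Indeed, if $M_w>1$ then $L\le M_w^2$. If $M_w=1$, the first bound
follows from (1). The second then follows from Lemma 1.2, because
$\min(C/q_w,\,q_w^C\tau^\theta)\le C\tau^{\theta/(C+1)}$.

\hd{Step 1: A chart}
Choose $d$ standard coordinates $z=(z_1,\dots,z_d)$ of $x-1$ which are
regular parameters on $G_0$ at $1$. Regular functions over $\FF_p$ have
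expansions in $\FF_p[[z]]$. These identify the open unit polydisc with the
set of points of $G_0(\bar O_w)$ that reduce to $1$.

The $z_i$ are integral combinations of the functions $\ell_j(x-1)$. By the
Cauchy--Binet formula some $d$ of the latter, say $y=(y_1,\dots,y_d)$, satisfy
$|\det(\partial y/\partial z)(0)|_w\ge1$. The coefficients of the series
$y(z)$ are bounded by $L$, so the inverse of its linear part has entries
bounded by $L^{d-1}$. Formal inversion shows that the coefficients of degree
$j$ of the inverse series $z(y)$ are bounded by $L^{2dj}$.

Choose $k$ so that $\cF$ injects into the space of $k$-jets at
$1\in G_0^n$. Put $b=k+2d(k+1)+1$, and take $\varpi\in O_w$ with
$|\varpi|_w=L^{-b}$. The substitution $y=\varpi t$ gives an injective analytic
map $\phi:O_w^d\to G_0(\bar O_w)$. Since $y$ is defined over $K_w$ and is
\'etale at $1$, every $\ell_j$ has its expansion in $K_w[[y]]$. So $\phi$
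takes values in $P_w$.

The form $\omega_0$ is a unit multiple of $dz_1\wedge\dots\wedge dz_d$, and
$|\det(\partial y/\partial z)|_w\le L^d$. Hence $\mu_w(P_w)\ge L^{-d-bd}$,
which is the first bound.

\hd{Step 2: The function on the chart}
Use these coordinates on each factor of $G_0^n$. The expansion of $F$ in $z$
has integral coefficients, and a unit coefficient in degree at most $k$. So
in the expansion in $y$ the coefficients of degree $j$ are bounded by
$L^{2dj}$. Substituting back $y=y(z)$, we see that one of degree at most $k$
has absolute value at least $L^{-k}$.

In the expansion in $t$, therefore, some coefficient of degree at most $k$
has absolute value at least $L^{-k-bk}$. Those of higher degree tend to $0$
and are bounded by $L^{(2d-b)(k+1)}=L^{-k-bk-1}$. Thus
$F\circ\phi^n=aF_1$, where $|a|_w\ge L^{-C}$ and $F_1$ is an integral
restricted power series in $t_1,\dots,t_{nd}$, over a finite extension of
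$K_w$, whose reduction is a non-zero polynomial of degree at most $k$.

The substitution $t_i\mapsto t_i+t_1^{(k+1)^{i-1}}$, for $i\ge2$, preserves
the Haar measure of $O_w^{nd}$. It turns the reduction of $F_1$ into a
constant multiple of a monic polynomial in $t_1$, of degree
$e\le(k+1)^{nd}$. By Weierstrass preparation [BGR, 5.2.2], $F_1$ becomes the
product of a series of constant absolute value $1$ and a monic polynomial of
degree $e$ in $t_1$.

Let $\tau'<1$. If $e=0$, the set where $|F_1|_w\le\tau'$ is empty. Otherwise,
for fixed $t_2,\dots,t_{nd}$, it lies in $e$ discs of radius $\tau'^{1/e}$.
Consequently the set of $t$ with $|F(\phi^n(t))|_w\le\tau$ has measure at most
$L^C\tau^\theta$, where $\theta=(k+1)^{-nd}$.

\hd{Step 3: Averaging}
For $x\in P_w^n$ the translate $F(x\,\cdot)$ lies in $\cF\otimes\bar K_w$ and
has norm $1$. Apply Step 2 to it and integrate over $x$.
\end{pf}

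\subsection*{3. Conjugacy classes and index}

For an element $c$ of the adjoint group we define a map $G^{2d}\to G$ by
$$\Psi_c(x_1,\dots,x_{2d})=[c^{x_1},c^{x_2}]\cdots[c^{x_{2d-1}},c^{x_{2d}}].$$

\begin{st}{Lemma 3.1}
If $1\ne c\in G_0^\ad(\bar\FF_p)$, then the differential of
$\Psi_c:G_0^{2d}\to G_0$ is surjective at some point.
\end{st}

\begin{pf}
Identify tangent spaces with $\gg$ by right translation. Let $a,b$ be
conjugates of $c$. Conjugating $b$ in the direction $X\in\gg$ moves $b$ in
the direction $(1-b)X$, and moves $[a,b]$ in the direction
$(a-aba^{-1}b^{-1})(1-b)X$. These directions form the space
$$W(a,b)=ab(1-a^{-1})(1-b)\gg.$$
The sum of all the $W(a,b)$ is a submodule of $\gg$. Suppose that it is
proper. Then $\gg$ has a simple quotient $\mathfrak q$ on which
$(1-a^{-1})(1-b)=0$ for all $a,b$. The submodule $\sum_b(1-b)\mathfrak q$ is
$0$ or $\mathfrak q$, and in both cases $c$ acts trivially on $\mathfrak q$.
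Since $G_0^\ad(\bar\FF_p)$ is simple, the whole group acts trivially. This
contradicts Lemma 1.3.

The image of the differential of $\Psi_c$ contains $\sum_ig_iW(a_i,b_i)$,
where $a_i=c^{x_{2i-1}}$, $b_i=c^{x_{2i}}$ and $g_i$ is the product of the
first $i-1$ commutators. We can choose the pairs $(a_i,b_i)$ one at a time so
that the partial sums increase strictly until they reach $\gg$.
\end{pf}

\begin{st}{Lemma 3.2}
If $w$ is good, every non-trivial continuous irreducible unitary
representation of $P_w$ has degree at least $q_w/C$.
\end{st}

\begin{pf}
We may assume that $q_w$ is large. If the representation factors through
$\cG_w(\FF_w)$, its degree is at least $(q_w-1)/2$ by [LS]. Otherwise
consider the last principal congruence subgroup on which it is non-trivial.
This subgroup acts through ${\rm Lie}\,\cG_w(\FF_w)$. The characters that
occur correspond to a $\cG_w(\FF_w)$-stable set of $\FF_w$-linear forms,
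containing some $\xi\ne0$. By Lemma 1.3 the form $\xi$ is not fixed by
$G_0(\bar\FF_p)$. Apply Lemma 1.2 to a non-zero coordinate of
$x\mapsto x\xi-\xi$. It shows that the orbit of $\xi$ has at least $q_w/C$
elements.
\end{pf}

\begin{st}{Proposition 3.3}
There is an integer $m=m(p,\Phi)$ with the following property. Let
$w\notin S$, and let $1\ne c\in G^\ad(K_w)$ satisfy $\|c\|_w=1$. Put
$\Theta=M_w/\delta_w(c)$. Then $\sigma=(\Psi_c)_*\nu_w^{2d}$ has a density
$f$ with respect to $\mu_w$, supported in $P_w$, and its $m$-th convolution
power satisfies
$$f^{*m}\le\Theta^C(1+Cq_w^{-2}).$$
\end{st}

\begin{pf}
For a set $I$ of $(2d-1)d$ standard coordinates on $\cA_0^{2d}$, let
$J_I(\tilde c,x)$ be the Jacobian of the map formed by $\Psi_c$ and these
coordinates. We use $\omega_0$ on every copy of $G_0$. Then
$J_I=\sum_jf_{Ij}(\tilde c)F_j(x)$, where $f_{Ij}\in\FF_p[G_0]$ and the $F_j$
are a basis of a fixed space $\cF$.

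By Lemma 3.1 all common zeros of the $f_{Ij}$ are central. By the
Nullstellensatz, the ideal they generate contains a power of every matrix
entry of the operator $c-1$. Since $\tilde c$ is integral, it follows that
$\max_I\|J_I(\tilde c,\cdot)\|\ge\delta_w(c)^C$. Put
$J(x)=\max_I|J_I(\tilde c,x)|_w$. Proposition 2.1 gives
$$\nu_w^{2d}\{x:J(x)\le\tau\}\le(2\Theta)^C\tau^\theta.$$

Now form the same maps with the coordinates $\ell_j$ in place of the standard
ones. These maps are defined over $K_w$ and send $P_w^{2d}$ into
$P_w\times O_w^{(2d-1)d}$. The standard coordinates are integral combinations
of the $\ell_j$. So at each $x$ one of the new Jacobians has absolute value at
least $J(x)$. By B\'ezout's theorem, a fibre of any of these maps contains at
most $C$ points at which the Jacobian is non-zero. The change of variables
formula gives, for Borel sets $Z\subseteq P_w$,
$$\mu_w^{2d}\{x\in P_w^{2d}:\Psi_c(x)\in Z,\ J(x)>\tau\}\le C\mu_w(Z)/\tau.$$
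Using the lower bound for $\mu_w(P_w)$ we obtain
$\sigma(Z)\le(2\Theta)^C(\tau^\theta+\mu_w(Z)/\tau)$.

Hence $\sigma$ has a density $f$. For $\lambda\ge1$ the set
$Z=\{f>\lambda\}$ has $\mu_w(Z)\le1/\lambda$. Taking $\tau=\lambda^{-1/2}$
gives $\sigma\{f>\lambda\}\le(2\Theta)^C\lambda^{-\theta/2}$. Fix an integer
$k\ge2$ with $1/(k-1)<\theta/2$. Then
$$\int f^{k/(k-1)}\,d\mu_w=\int f^{1/(k-1)}\,d\sigma\le(2\Theta)^C.$$
By Young's inequality $f^{*k}\le\|f\|_{k/(k-1)}^k\le(2\Theta)^C$.

Put $m=6k$. If $\Theta>1$, then $\Theta\ge q_w\ge2$, and we are done because
convolution with $f$ does not increase the supremum.

If $\Theta=1$, then $w$ is good. On $P_w$ write
$f^{*k}=\mu_w(P_w)^{-1}+f_0$, where $f_0$ has mean zero and $|f_0|\le C$.
Left convolution by $f_0$ on $L^2(P_w)$ has Hilbert--Schmidt norm at most
$C$. It kills the constants and commutes with right translations. By Lemma
3.2 its non-zero singular values have multiplicity at least $q_w/C$, so its
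operator norm is at most $Cq_w^{-1/2}$. Therefore
$$\|f_0^{*6}\|_\infty\le\|f_0\|_2\|f_0^{*5}\|_2\le Cq_w^{-2}.$$
Since $f^{*m}=\mu_w(P_w)^{-1}+f_0^{*6}$ on $P_w$, the result follows from (1).
\end{pf}

\begin{st}{Theorem 3.4}
Let $Q\le G^\ad(\Ad^S)$ be compact, and let $U\le G(\Ad^S)$ be a compact open
subgroup containing $[a,b]$ for all $a,b\in Q$. Let $c\in G^\ad(\Ad^S)$
satisfy $\delta^S(c)>0$ and $\|c\|_w=1$ for all $w\notin S$. Then
$$\nu\{x\in P:c^x\in Q\}^{2dm}\le
\left(\frac{q^{g+1}M}{\delta^S(c)}\right)^{C}\mu^S(U).$$
\end{st}

\begin{pf}
Choose $2dm$ independent random elements $x_i$ of $P$, and multiply the $m$
resulting values of $\Psi_c$. If every $c^{x_i}$ lies in $Q$, the product
lies in $U$. The components of the product at different places are
independent. By Proposition 3.3 its distribution is therefore bounded by
$\mu^S$ times
$$\prod_{w\notin S}\big(M_w/\delta_w(c)\big)^C(1+Cq_w^{-2})\le
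\big(M/\delta^S(c)\big)^C\zeta_K(2)^C.$$
By Weil's theorem $\zeta_K(2)\le\frac83(1+q^{-3/2})^{2g}\le q^{g+2}$.
\end{pf}

\begin{pf}[Proof of Theorem B]
Choose frames as in Lemma 1.1 for the image of $U$, so that $U\le P$. Let
$U_1$ be the closure of $\Delta$ in $U$. By strong approximation $U_1$ is open
and $\Delta_0/\Delta=U/U_1$. The proportion of points fixed by $\gamma$ is at
most $|P:U|\cdot\nu\{x\in P:\gamma^x\in U_1\}$. The image $c$ of $\gamma$ in
$G^\ad(K)$ is not $1$, so $\delta^S(c)>0$. Apply Theorem 3.4 to $U_1$ and its
image $Q$. Since $\mu^S(U_1)=\mu^S(U)/|\Delta_0:\Delta|$, the theorem holds
with $\varepsilon=1/(2dm)$.
\end{pf}

\subsection*{4. Hecke translates}

We start with two lemmas over $\bar\FF_p$. All subalgebras contain $1$, and we
write $n_i=\dim V_i\ge2$.

\begin{st}{Lemma 4.1}
Let $B_0^u$ be the unipotent radical of $B_0$. If $c\in G_0$ lies in no
proper parabolic subgroup containing $B_0$, then $B_0^u$ and $c$ generate
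$G_0$.
\end{st}

\begin{pf}
Write $c\in B_0^unB_0^u$ with $n$ normalizing $T_0$. Let $J$ be the closed
connected subgroup generated by $B_0^u$ and $nB_0^un^{-1}$. It is normalized
by $T_0$. The parabolic subgroup $JT_0$ contains $B_0$ and $nB_0n^{-1}$, hence
$n$, hence $c$. So $JT_0=G_0$. Then $J$ is normal, and $J=G_0$.
\end{pf}

\begin{st}{Lemma 4.2}
\begin{itemize}
\item[(i)] A $G_0$-stable subalgebra of $\End(V_i)$ has dimension $1$ or
$n_i^2$.
\item[(ii)] If $i\ne j$ and $n_i=n_j$, no $G_0$-stable subalgebra of
$\End(V_i)\times\End(V_j)$ has dimension $n_i^2$.
\end{itemize}
\end{st}

\begin{pf}
The radical of such a subalgebra maps each simple module $V_i$ into a proper
$G_0$-submodule, so it is zero. As $G_0$ is connected, it fixes the central
idempotents. Hence exactly one simple factor $\End(W)$ acts non-trivially on
$V_i$.

As $G_0$ is simply connected, its action on $\End(W)$ comes from an action on
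$W$. Then $V_i\cong W\otimes W'$ as $G_0$-modules, where $W'$ is the
multiplicity space. Both factors are simple, and their highest weights add up
to a fundamental weight. So $\dim W=1$, or $W\cong V_i$ as $G_0$-modules.
This proves (i). In (ii) we have $V_i\not\cong V_j$, so the only possible
dimensions are $1$, $2$, $n_i^2+1$ and $2n_i^2$.
\end{pf}

Let $X=G(K)\backslash G(\Ad)$, with invariant probability measure $\mm$.
Fix a real number $R\ge2$.

\hd{Definition} For $y\in X$ let $\cN(y)$ be the set of elements $c\ne1$ of
$y^{-1}G^\ad(K)y$ with
$$\|c\|_v\le R\quad(v\in S),\qquad\|c\|_w=1\quad(w\notin S).$$
For a good place $w$ and $0<\tau\le\infty$, let $Y(w,\tau)$ be the set of
$y\in X$ for which some $c\in\cN(y)$ has $\delta_w(c)=1$ and
$\delta(c)\le\tau$.

\medskip
For $c\in\cN(y)$ almost all $\delta_w(c)$ equal $1$, and $\delta(c)>0$. For
$u\in P$ we have $\cN(yu)=\cN(y)^u$, and conjugation by $u$ preserves every
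$\delta_w$.

\begin{st}{Proposition 4.3}
There is a constant $C_0=C_0(p,\Phi)$ with the following property. Let $w$ be
good, and suppose that $\eta=\mm(Y(w,\tau))\ge C_0/q_w$. Put $\rho_v=R$ for
$v\in S$, $\rho_w=q_w^{C_0}$, and $\rho_v=1$ at all other places. Then there
are $x\in G(\Ad)$ and $\Sigma\subseteq G^\ad(K)$ such that:
\begin{itemize}
\item[(a)] for $\gamma\in\Sigma$ we have $\|\gamma^x\|_v\le\rho_v$ at all
places $v$, and $\delta(\gamma^x)\le q_w^{C_0}\tau$;
\item[(b)] $|\Sigma|\ge\eta q_w/C_0$;
\item[(c)] no proper $\Sigma$-stable subalgebra of $\cA\otimes\bar K_w$
contains all the commutators $[\gamma,\gamma']$ with
$\gamma,\gamma'\in\Sigma$.
\end{itemize}
\end{st}

\begin{pf}
By Lang's theorem and Hensel's lemma, $\cG_w$ has a Borel subgroup and a
maximal torus in it, both defined over $O_w$. We may assume that the frame
carries them to $B_0$ and $T_0$, since conjugation by $G_0(\bar O_w)$ changes
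no norm. The sum of the positive coroots is a cocharacter defined over $O_w$.
Let $a\in G(K_w)$ be its value at $\pi_w^{-1}$. Then $\|a\|_w\le q_w^C$, and
$|\chi(a)|_w\ge q_w$ for every positive root $\chi$.

\hd{Step 1: The set $\Sigma$}
Define $Y'$ like $Y(w,\tau)$, with the extra condition that the reduction
$\bar c$ of $c_w$ lies in no proper parabolic subgroup containing $B_0$.

If $\delta_w(c)=1$ then $\bar c\ne1$, so no proper parabolic subgroup contains
all the conjugates of $\bar c$. Apply Lemma 1.2 to the equations of the
finitely many standard parabolic subgroups, composed with $u\mapsto\bar c^u$.
It shows that, for $y\in Y(w,\tau)$, we have $yu\in Y'$ for all $u\in P_w$
outside a set of measure $C/q_w$. As $q_w\ge C_0$, we get
$\mm(Y')\ge\eta/2$ if $C_0$ is large.

By Fubini's theorem there is $x\in G(\Ad)$ such that
$$\Omega=\{u\in P_w:xua^{-1}\in Y'\}$$
has measure at least $\eta/2$. For $u\in\Omega$ choose, measurably,
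$\gamma_u\in G^\ad(K)$ such that $c_u=\gamma_u^{xua^{-1}}$ is as in the
definition of $Y'$. Put $\Sigma=\{\gamma_u:u\in\Omega\}$. Since
$\gamma_u^x=c_u^{au^{-1}}$, condition (a) holds.

\hd{Step 2: Escape from subalgebras}
Let $\cE$ be one of the ambient algebras in Lemma 4.2, taken over $\bar K_w$.
Let $\cD$ be a subalgebra of $\cE$ whose dimension $e$ is excluded by that
lemma. We claim that
$$\nu_w\{u\in\Omega:\gamma_u\mbox{ stabilizes }\cD\}\le C/q_w.\eqno(3)$$

Let $\xi\in\bigwedge^e\cE$ be a Pl\"ucker vector of $x_w^{-1}\cD x_w$. Use the
maximum norm on $\bigwedge^e\cE$ given by the standard basis. The coordinates
of the function $u\mapsto au^{-1}\cdot\xi$ lie in $\cF\otimes\bar K_w$ for a
fixed space $\cF$. Scale $\xi$ so that the largest norm of this function on
$G_0(\bar O_w)$ is $1$. By Lemma 1.2 the vector $\xi'=au^{-1}\cdot\xi$ has
norm $1$ for all $u\in P_w$ outside a set of measure $C/q_w$.

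Consider such a $u\in\Omega$. Let $t\mapsto e_\chi(t)$ be the root subgroup
of a positive root $\chi$. For all $t\in\bar K_w$ with $|t|_w\le q_w$, the
vector
$$e_\chi(t)\cdot\xi'=a\,e_\chi(t/\chi(a))\,u^{-1}\cdot\xi$$
has norm at most $1$. So the non-constant coefficients of this polynomial in
$t$ have norm less than $1$. Thus the reduction of $\xi'$ is fixed by $B_0^u$.

Now $\xi'$ is a Pl\"ucker vector of a conjugate $\cD'$ of $\cD$. The integral
elements of $\cD'$ reduce to a subalgebra $\bar\cD$ of dimension $e$ over
$\bar\FF_p$, whose Pl\"ucker vector is the reduction of $\xi'$. If $\gamma_u$
stabilized $\cD$, then $c_u$ would stabilize $\cD'$, and $\bar c_u$ would
stabilize $\bar\cD$. By Lemma 4.1 the algebra $\bar\cD$ would be $G_0$-stable,
contrary to Lemma 4.2. This proves (3).

\hd{Step 3: Conclusion}
For $\gamma\in\Sigma$ let $\cD_{\gamma,i}\subseteq\End(V_i)$ be the algebra
generated by a lift of $\gamma$. It is commutative and, as $\gamma\ne1$, it
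contains a non-scalar element. So (3) applies to it. It is stabilized by
$\gamma$, and therefore $\nu_w\{u\in\Omega:\gamma_u=\gamma\}\le C/q_w$. This
gives (b).

If $C_0$ is large, (3) shows that $\Sigma$ stabilizes no subalgebra of an
excluded dimension. Let $\cD$ be a $\Sigma$-stable subalgebra of
$\cA\otimes\bar K_w$ containing the commutators. Its projection to
$\End(V_i)$ is either surjective or consists of scalars. In the second case
$\Sigma$ would stabilize $\cD_{\gamma,i}$, which is impossible. So each $V_i$
is a simple $\cD$-module. If $V_i$ and $V_j$, with $i\ne j$, were isomorphic
$\cD$-modules, the projection of $\cD$ to $\End(V_i)\times\End(V_j)$ would
have the excluded dimension $n_i^2$. By the density theorem
$\cD=\cA\otimes\bar K_w$.
\end{pf}

\subsection*{5. Cusps, genus and discriminant}

From now on constants may depend on the groups ${\bf H}_i$, but on nothing
else. Note that $q$ and the degrees of the places in $S$ are bounded in terms
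of the fields $k_i$. Logarithms are to the base $q$. We put
$$\dd=g+\log M+2.$$

By Weil's theorem there are at least $(q^n-(2+7g)q^{n/2})/n$ places of degree
$n$ [St, Corollary 5.2.10]. The places that are not good have total degree at
most $C+\log M$. So, if $n\ge C\log\dd$, there are at least $q^n/(2n)$ good
places of degree $n$.

\begin{st}{Lemma 5.1}
Let $T\ge R$, and let $Y\subseteq X$ be measurable. Suppose that for each
$y\in Y$ some $c\in\cN(y)$ satisfies $T^{-2}\le\delta(c)\le\tau$. If
$n\ge C\log(\dd+\log T)$, then at least $q^n/(4n)$ good places $w$ of degree
$n$ satisfy $\mm(Y(w,\tau))\ge\mm(Y)/2$.
\end{st}

\begin{pf}
Choose such a $c=c(y)$ measurably. Then
$\delta^S(c)\ge T^{-2}R^{-s}\ge T^{-s-2}$. At a good place, $\delta_w(c)<1$
implies $\delta_w(c)\le q_w^{-1}$. So there are at most $(s+2)\log T$ good
places with $\delta_w(c)<1$. By averaging, there are at most $2(s+2)\log T$
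good places $w$ for which $\{y\in Y:\delta_w(c(y))<1\}$ has measure greater
than $\mm(Y)/2$. This number is at most $q^n/(4n)$, and every other good place
has the required property.
\end{pf}

The following set plays the role of the deep part of the cusps:
$$Z(T)=\{y\in X:\delta(c)<1/T\mbox{ for some }c\in\cN(y)\}.$$
It is invariant under $P$.

\begin{st}{Proposition 5.2}
There is a constant $C_1\ge1$ such that $\mm(Z(T))\le T^{-1/C_1}$ for all
$T\ge(\dd R)^{C_1}$.
\end{st}

\begin{pf}
Let $Y$ be the set of $y$ for which some $c\in\cN(y)$ has
$T^{-2}\le\delta(c)<T^{-1}$. Let $n$ be the largest integer with
$q^{C_0n}<T$. If $C_1$ is large, Lemma 5.1 gives a good place $w$ of degree
$n$ with $\mm(Y(w,1/T))\ge\mm(Y)/2$.

Suppose that $\mm(Y)\ge2C_0q^{-n}$, and take $x$ and $\Sigma$ from Proposition
4.3. Then $\delta(\gamma^x)<1$ for all $\gamma\in\Sigma$. Consider the
$K$-linear operator $(\gamma_1-1)\cdots(\gamma_k-1)$ on $\cA$, where
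$\gamma_i\in\Sigma$. At a place $v$, the $j$-th elementary symmetric function
of its eigenvalues has absolute value at most
$\prod_i\delta_v(\gamma_i^x)^j$. For $j\ge1$ it therefore vanishes, by the
product formula.

So the operators $\gamma-1$ generate a semigroup of nilpotent operators. By
Levitzki's theorem they are strictly triangular in a common basis. Hence
$\Sigma$ generates a unipotent subgroup of $G^\ad(\bar K_w)$, which lies in a
Borel subgroup [H, \S30.4]. The corresponding Borel subgroup of $G$ spans a
proper subalgebra of $\cA\otimes\bar K_w$. This contradicts Proposition
4.3(c).

Thus $\mm(Y)<2C_0q^{-n}\le2C_0qT^{-1/C_0}$. Apply this to $T,T^2,T^4,\dots$
and add. We get $\mm(Z(T))\le CT^{-1/C_0}$, which is at most $T^{-1/C_1}$ if
$C_1$ is large.
\end{pf}

To bound the genus we use two classical inequalities, both valid in every
characteristic.
\begin{itemize}
\item Castelnuovo's bound implies that a non-degenerate, geometrically
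integral curve of degree $e$ in $\mathbb P^r$, with $r\ge2$, has geometric
genus at most $e^2/(2r-2)$. See [Rat, \S2] for positive characteristic.
\item If $E=E_1E_2$, where $E_i$ has genus $g_i$ and index $m_i$ in $E$, then
$E$ has genus at most $m_1g_1+m_2g_2+(m_1-1)(m_2-1)$ [St, Theorem 3.11.3].
\end{itemize}
We write $L(D)$ for the Riemann--Roch space of a divisor $D$.

\begin{st}{Lemma 5.3}
For every integer $b\ge1$ there is a constant $C(b)$ with the following
property. Let $n>8b^2$ be prime, and let $D$ be an effective divisor with
$\deg D\le n/(2b)$. Suppose that more than $g$ places $w$ of degree $n$ satisfy
$$\dim L(bw+D)\ge n/b.$$
Then $g\le C(b)n$.
\end{st}

\begin{pf}
For each of these places let $E_w$ be the subfield of $K$ generated over
$\FF_q$ by $L(bw+D)$. Put $r=\dim L(bw+D)-1\ge n/(2b)$. Since
$1\in L(bw+D)$, the field $E_w$ is the function field of a non-degenerate
curve in $\mathbb P^r$. Its degree $e$ satisfies $e\ge r$ and
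$e\,[K:E_w]\le2bn$. Hence $[K:E_w]\le4b^2$, and by Castelnuovo's bound $E_w$
has genus at most $C(b)n$.

Let $E$ be the compositum of all the $E_w$. It is already the compositum of at
most $4b^2$ of them. By the second inequality $E$ has genus at most $C(b)n$,
for a larger $C(b)$.

We claim that each $w$ is totally ramified in $K/E$. Its residue degree over
$E$ divides the prime $n$ and is at most $4b^2$, so it is $1$. Thus the place
$w_0$ of $E$ below $w$ has degree $n$. Since $\dim L(D)\le\deg D+1<n/b$, some
$f\in L(bw+D)\subseteq E$ has a pole at $w$. Every place of $K$ above $w_0$ is
a pole of $f$ of degree at least $n>\deg D$, and so equals $w$. This proves
the claim.

Let $E'$ be the separable closure of $E$ in $K$. Then $K/E'$ is purely
inseparable, so $E'$ has genus $g$. If $E'\ne E$, at least $g+1$ places of
$E'$ of degree $n$ are ramified over $E$. The Hurwitz formula then gives
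$$n(g+1)\le2g-2+2[E':E]<2g+8b^2,$$
which is false. So $E'=E$, and $g\le C(b)n$.
\end{pf}

\begin{st}{Theorem 5.4}
Suppose that $X_R=\{y\in X:\cN(y)\ne\emptyset\}$ has measure at least
$\eta>0$. Then
$$q^gM\le(R/\eta)^C.$$
\end{st}

\begin{pf}
Put $T=(\dd R/\eta)^{C_1}$. By Proposition 5.2 the set $Y=X_R\setminus Z(T)$
has measure at least $\eta/2$. Let $C_2$ be a large constant, and choose a
prime $n$ with
$$C_2\log(\dd R/\eta)\le n\le2C_2\log(\dd R/\eta).$$
By Lemma 5.1 there are more than $g$ good places $w$ of degree $n$ with
$$\mm(Y(w,\infty))\ge\eta/4\ge C_0q^{-n/2}.$$
Fix one of them, and take $x$, $\Sigma$ and $\rho_v$ from Proposition 4.3.
Then $|\Sigma|\ge q^{n/2}$.

By part (c) of that proposition, $\cA$ has a $K$-basis
$b_1=1,b_2,\dots,b_N$ in which each new element is of one of three kinds: a
commutator of two elements of $\Sigma$, a product of two earlier basis
elements, or the image of an earlier basis element under an element of
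$\Sigma$. By induction
$$|x_v^{-1}b_ix_v|_v\le\rho_v^{2^i}\quad\mbox{for all }v.$$

The discriminant $\det(\tr(b_ib_j))$ lies in $K^*$. At a place
$v\notin S\cup\{w\}$ the elements $x_v^{-1}b_ix_v$ lie in $\Lambda_v$, so the
discriminant has absolute value at most $M_v^{-1}$. At the other places its
absolute value is at most $\rho_v^C$. Since $M_w=1$, the product formula gives
$M\le(Rq^n)^C$. Thus $\log M\le Cn$.

An element $\gamma\in\Sigma$ is determined by the $N^2$ functions
$\tr(\gamma(b_i)b_j)\in K$. They lie in $L(bw+D)$, where the integer
$b\ge2N^2$ depends only on $p$ and $\Phi$, and $D$ is an effective divisor
supported on $S$, independent of $w$, with $\deg D\le C\log R$. Therefore
$$\dim L(bw+D)\ge N^{-2}\log|\Sigma|\ge n/b.$$
If $C_2$ is large, Lemma 5.3 applies and gives $g\le Cn$.

We have shown that $\dd\le Cn\le C\log\dd+C\log(R/\eta)$. Since
$R/\eta\ge2$, this implies $\dd\le C\log(R/\eta)$.
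\end{pf}

\subsection*{6. The thin part}

Let $\Gamma$ be a congruence lattice and let $\Delta$ be its inverse image in
$G(K)$.

\begin{st}{Theorem 6.1}
Let $R\ge2$. Let $\eta$ be the proportion of $h\in\Delta\backslash H$ for
which some $\gamma\ne1$ in $\Gamma$ satisfies $\|\gamma^h\|_v\le R$ for all
$v\in S$. Then
$$\eta\le R\,\mu_S(\Delta\backslash H)^{-\alpha},$$
where $\alpha>0$ depends only on the groups ${\bf H}_i$.
\end{st}

\begin{pf}
We may assume that $\eta>0$. Let $Q$ and $U$ be the closures of $\Gamma$ in
$G^\ad(\Ad^S)$ and of $\Delta$ in $G(\Ad^S)$. Then $Q$ is compact. By the
congruence hypothesis and strong approximation, $U$ is compact open and
$\Delta=G(K)\cap U$. Commutators of elements of $\Gamma$ lie in $\Delta$, so
commutators of elements of $Q$ lie in $U$. Choose frames for $Q$ as in
Lemma 1.1.

Let $E$ be the set of $y\in X$ for which some $c\in\cN(y)$ has its component
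$c^S$ away from $S$ in $Q$. If $h$ is as in the statement, then $(h,u)\in E$
for every $u\in U$. So $\mm(E)\ge\eta$ by (2). Since $E\subseteq X_R$,
Theorem 5.4 gives $q^gM\le(R/\eta)^C$.

Put $T=(\dd R/\eta)^{C_1}$, so that $T\le(R/\eta)^C$ and
$\mm(Z(T))\le\eta/2$. As $Z(T)$ is $P$-invariant,
$$\eta/2\le\mm(E\setminus Z(T))
=\int_{X\setminus Z(T)}\nu\{u\in P:yu\in E\}\,d\mm(y).$$
Hence there is $y\notin Z(T)$ with
$$\sum_{c\in\cN(y)}\nu\{u\in P:(c^S)^u\in Q\}\ge\eta/2.\eqno(4)$$

Distinct $c,c'\in\cN(y)$ satisfy $\max_{v\in S}\|c-c'\|_v\ge1/(RT)$.
Otherwise $c^{-1}c'$ would lie in $\cN(y)$ and have $\delta(c^{-1}c')<1/T$.
So $\cN(y)$ is a $1/(RT)$-separated subset of the ball of radius $R$ in
$\prod_{v\in S}\End(\cA\otimes K_v)$. This normed space depends only on the
groups ${\bf H}_i$. Hence $|\cN(y)|\le(RT)^C$.

So one term of (4) is at least $(\eta/R)^C$. The corresponding $c$ has
$\delta^S(c)\ge T^{-1}R^{-s}$. Theorem 3.4 now gives
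$\mu^S(U)\ge(\eta/R)^C$, and (2) gives
$\mu_S(\Delta\backslash H)\le(R/\eta)^C$. Take $\alpha=1/C$.
\end{pf}

\begin{pf}[Proof of Theorem A]
The group $H$ is transitive on chambers. Fix a chamber $\cc_0$, with compact
open stabilizer $I\le H$. Let $\bar\Delta$ be the image of $\Delta$ in
$\Gamma$. For every $\Gamma$-invariant set $\mathcal C$ of chambers,
$$\mu_S\big(\Delta\backslash\{h:h\cc_0\in\mathcal C\}\big)
=\frac{\mu_S(I)\,|\Gamma:\bar\Delta|}{|\ker(\Delta\to\Gamma)|}
\sum_{\cc\in\Gamma\backslash\mathcal C}|\Gamma_\cc|^{-1}.$$
The kernel is central, so its order is bounded. It follows that
$\vol(\Gamma)\le C\mu_S(\Delta\backslash H)$. It also follows that
$\vol_{\le r}(\Gamma)/\vol(\Gamma)$ is the proportion of
$h\in\Delta\backslash H$ for which $h\cc_0$ is $r$-thin.

The elements of $H^\ad$ that move $\cc_0$ by at most $1$ form a compact set.
If $\gamma$ moves $h\cc_0$ by at most $r$, then $\gamma^h$ is a product of
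$r+1$ elements of this set. So $\|\gamma^h\|_v\le C^{r+1}$ for $v\in S$.
Apply Theorem 6.1 with $R=C^{r+1}$.
\end{pf}

\begin{pf}[Proof of Corollary C]
As $G$ is anisotropic, $\Delta\backslash H$ is compact, and the trace equals
$\int_{\Delta\backslash H}\sum_{\gamma\in\Delta}f(\gamma^h)\,dh$. The central
elements give the main term. Apply Theorem 6.1 to the image $\Gamma$ of
$\Delta$, whose inverse image contains $\Delta$ with bounded index. It shows
that the non-central terms all vanish outside a set of measure
$O(V^{1-\alpha})$. It remains to bound the number of non-zero terms at each
$h$.

Choose frames for the image of $U$. Let $H_1$ be the open subgroup of $H$
defined by $|h-1|_v<1$ for all $v\in S$. Suppose that $\gamma\in\Delta$ and
$\gamma^h\in H_1$. We have $|\gamma-1|_w\le1$ for $w\notin S$. By the product
formula, as in Proposition 5.2, multiplication by $\gamma-1$ on $\cA$ is
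nilpotent. So $\gamma$ is unipotent.

Gille [Gi] proved that, if $G$ is simply connected and $[K:K^p]\le p$, every
unipotent element of $G(K)$ lies in the unipotent radical of a parabolic
$K$-subgroup. Hence $\gamma=1$. So the number of non-zero terms is at most the
number of cosets of $H_1$ that meet the support of $f$.
\end{pf}

\begin{pf}[Proof of Corollary D]
Here $\mathcal B$ is the $(q_0+1)$-regular tree and its chambers are the
edges. An edge that is not $1$-thin has trivial stabilizer, and so do its
endpoints. By Theorem A there are at least
$\vol(\Gamma)-C\vol(\Gamma)^{1-\alpha}$ orbits of such edges. The sum of
$|\Gamma_x|^{-1}$ over the orbits of vertices $x$ equals
$2\vol(\Gamma)/(q_0+1)$, and this bounds the number of orbits of their
endpoints. The first Betti number of a graph is at least the number of edges
minus the number of vertices of any finite subgraph.
\end{pf}

We finish by showing that the hypothesis and the shape of Theorem A are both
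needed.

\hd{Remarks 6.2}
\begin{itemize}
\item[a)] The congruence hypothesis cannot be dropped in rank one. Let
$\Gamma$ be a torsion-free cocompact arithmetic lattice in $PGL_2(k)$. It is
free of rank at least $2$, so it has subgroups of every finite index that
contain $[\Gamma,\Gamma]$. There is a single $r$ such that every edge is
$r$-thin for all these subgroups.
\item[b)] One cannot save more than a power of the volume. Let $\Gamma$ be the
image of the principal congruence subgroup of $SL_2(\FF_q[t])$ whose level is
a polynomial of degree $n\ge1$. Then $\vol(\Gamma)\asymp q^{3n}$. The quotient
of the tree by $SL_2(\FF_q[t])$ is a ray [Se, II.1.6]. One of its edges has as
stabilizer the group of upper triangular matrices with entries of degree at
most $n$. This group has order $(q-1)q^{n+1}$ and meets the congruence
subgroup in a group of order $q$. All edges above it are therefore $0$-thin,
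and $\vol_{\le0}(\Gamma)\gg q^{2n}$. So $\alpha\le1/3$ for $PGL_2$. We make no
claim about the best value of $\alpha$.
\end{itemize}

\subsection*{References}

\begin{itemize}
\item[{[A+]}] M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov,
J. Raimbault and I. Samet: On the growth of $L^2$-invariants for sequences of
lattices in Lie groups, {\it Ann. of Math.} {\bf 185} (2017), 711--790.
\item[{[AGKS]}] A. Aizenbud, D. Gourevitch, D. Kazhdan and E. Sayag, with an
appendix by I. Glazer and Y. Hendel: On Harish-Chandra's integrability theorem
in positive characteristic, arXiv:2602.16389.
\item[{[BGR]}] S. Bosch, U. G\"untzer and R. Remmert: {\it Non-Archimedean
Analysis}, Springer, 1984.
\item[{[EM]}] A. Eskin and G. Margulis: Recurrence properties of random walks
on finite volume homogeneous manifolds, in {\it Random Walks and Geometry},
de Gruyter, 2004, 431--444.
\item[{[FL]}] T. Finis and E. Lapid: An approximation principle for congruence
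subgroups, {\it J. Eur. Math. Soc.} {\bf 20} (2018), 1075--1138.
\item[{[Fr]}] M. Fr\c{a}czyk: Strong limit multiplicity for arithmetic
hyperbolic surfaces and $3$-manifolds, {\it Invent. Math.} {\bf 224} (2021),
917--985.
\item[{[FHR]}] M. Fr\c{a}czyk, S. Hurtado and J. Raimbault: Benjamini--Schramm
convergence of arithmetic locally symmetric spaces, arXiv:2602.01784.
\item[{[GaL]}] D. Gaitsgory and J. Lurie: {\it Weil's Conjecture for Function
Fields}, Volume I, Annals of Mathematics Studies 199, Princeton, 2019. The
complete proof is in their manuscript of the same title.
\item[{[Ge]}] E.-U. Gekeler: {\it Drinfeld Modular Curves}, Lecture Notes in
Mathematics 1231, Springer, 1986.
\item[{[GeL]}] T. Gelander and A. Levit: Invariant random subgroups over
non-Archimedean local fields, {\it Math. Ann.} {\bf 372} (2018), 1503--1544.
\item[{[GLM]}] T. Gelander, A. Levit and G. Margulis: Effective discreteness
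radius of stabilisers for stationary actions, arXiv:2103.11875.
\item[{[Gi]}] P. Gille: Unipotent subgroups of reductive groups in
characteristic $p>0$, {\it Duke Math. J.} {\bf 114} (2002), 307--328.
\item[{[GHS]}] I. Glazer, Y. Hendel and S. Sodin: Integrability of pushforward
measures by analytic maps, arXiv:2202.12446.
\item[{[Go]}] W. T. Gowers: Quasirandom groups, {\it Combin. Probab. Comput.}
{\bf 17} (2008), 363--387.
\item[{[H]}] J. E. Humphreys: {\it Linear Algebraic Groups}, Springer, 1975.
\item[{[LS]}] V. Landazuri and G. M. Seitz: On the minimal degrees of
projective representations of the finite Chevalley groups, {\it J. Algebra}
{\bf 32} (1974), 418--443.
\item[{[La]}] M. Larsen: Maximality of Galois actions for compatible systems,
{\it Duke Math. J.} {\bf 80} (1995), 601--630.
\item[{[Pi]}] R. Pink: Compact subgroups of linear algebraic groups,
{\it J. Algebra} {\bf 206} (1998), 438--504.
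\item[{[Pr]}] G. Prasad: Strong approximation for semi-simple groups over
function fields, {\it Ann. of Math.} {\bf 105} (1977), 553--572.
\item[{[Rai]}] J. Raimbault: On the convergence of arithmetic orbifolds,
{\it Ann. Inst. Fourier} {\bf 67} (2017), 2547--2596.
\item[{[Rat]}] J. Rathmann: The uniform position principle for curves in
characteristic $p$, {\it Math. Ann.} {\bf 276} (1987), 565--579.
\item[{[SX]}] P. Sarnak and X. Xue: Bounds for multiplicities of automorphic
representations, {\it Duke Math. J.} {\bf 64} (1991), 207--227.
\item[{[Se]}] J.-P. Serre: {\it Trees}, Springer, 1980.
\item[{[St]}] H. Stichtenoth: {\it Algebraic Function Fields and Codes},
2nd edition, Springer, 2009.
\end{itemize}

\end{document}
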